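\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\bp{\begin{proof}}
\newcommand\ep{\end{proof}}

\newcommand\End{\operatorname{End}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Rep{\operatorname{Rep}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\SU{\mathrm{SU}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\EE}{{\mathbb E}}
\newcommand\eps{\varepsilon}

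\begin{document}

\title[Simplicity, factoriality and nuclearity]{Simplicity, factoriality and nuclearity for quantum groups monoidally equivalent to $q$-deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a compact quantum group monoidally equivalent to the $q$-deformation of a compact connected semisimple Lie group. We prove that the reduced C$^*$-algebra $C(G)$ is simple if and only if the fiber functor defining $G$ does not factor through a proper Levi subgroup, and that $L^\infty(G)$ is then a noninjective factor. This settles the simplicity and factoriality problems for all free orthogonal quantum groups and all quantum automorphism groups of $\delta$-forms. It also shows that, for every $G$ in our class, nuclearity of $C(G)$ implies coamenability. Simplicity is deduced from a theorem on nonergodic actions: under the same condition on $G$, every unitary tensor functor from $\Rep G$ into the correspondences over a simple unital C$^*$-algebra defines a simple C$^*$-algebra.
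\end{abstract}

\maketitle

\section*{Introduction}

By Woronowicz's duality theorem~\cite{Wor}, a compact quantum group $G$ is determined by its representation category together with a unitary fiber functor. The work of Bichon, De Rijdt and Vaes~\cite{BDRV}, Pinzari and Roberts~\cite{PR}, De Commer and Yamashita~\cite{DCY} and Neshveyev~\cite{Nes} has extended this duality to actions, so that every $G$-C$^*$-algebra is now known to arise from a weak unitary tensor functor on $\Rep G$. These results explain how to build an algebra from a functor. They do not tell us whether the algebra is simple, whether it is nuclear, or whether it generates a factor.

Such questions have remained open even for fiber functors on $\Rep\SU_q(2)$. The corresponding quantum groups are the free orthogonal quantum groups $O_A^+$, where $A\in\mathrm{GL}_n(\C)$ and $A\bar A=\pm1$. For $n\ge3$, Vaes and Vergnioux~\cite{VV} proved that $L^\infty(O^+_A)$ is a full factor if $\|A\|^2\le\Tr(A^*A)/\sqrt5$, and that the reduced algebra $C(O_A^+)$ is simple if $\|A\|^8\le\frac38\Tr(A^*A)$. Brannan~\cite{Bra} obtained similar results for trace-preserving quantum automorphism groups of C$^*$-algebras of dimension at least $8$. These proofs rest on explicit norm estimates, and for each $n$ the above inequalities cover only a compact set of matrices $A$. As for nuclearity, coamenability of $G$ always implies that $C(G)$ is nuclear, and Ruan~\cite{Rua} proved the converse in the Kac case. Beyond that case the converse is an old problem~\cite{BMT,Tom1}, and the known criteria assume in addition the existence of a character or of an invariant state on $C(G)$, see~\cite{Tom1,NV}.

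We answer these questions for the quantum groups defined by fiber functors on $\Rep H$, where $H$ is the $q$-deformation of any compact connected semisimple Lie group. There is a dichotomy. If the functor factors through a proper Levi subgroup of $H$, then $C(G)$ has a proper quotient of the same nature. If it does not, then $C(G)$ is simple, the Haar state is its only KMS state, and $L^\infty(G)$ is a noninjective factor (Theorem~\ref{tmain}). In rank one the second alternative holds whenever the functor changes dimensions. Hence it applies to every $O_A^+$ with $n\ge3$, and to the quantum permutation groups $S_5^+$, $S_6^+$ and $S_7^+$. In general, induction on the rank shows that $C(G)$ is nuclear only if $G$ is coamenable (Theorem~\ref{tnuc}). The simplicity statement is a special case of a result about arbitrary free actions on unital C$^*$-algebras (Theorem~\ref{tfree}).

The proof treats $\hat G$ as a subgroup of the complexification of $H$ acting on the flag manifold. Simplicity then becomes an analogue of the theorem of Bekka, Cowling and de la Harpe on Zariski dense subgroups~\cite{BCH}. The role of the flag manifold is played by the torus-invariant part of the linking algebra between $G$ and $H$, which is the Poisson boundary of $\hat G$ by~\cite{Izu,INT,Tom2,DRV}. We show that it has a unique stationary state unless the functor factors through a proper Levi subgroup. For the boundaries of free orthogonal quantum groups, uniqueness of the stationary state was proved by Kalantar, Kasprzak, Skalski and Vergnioux~\cite{KKSV}. Our argument uses the $R$-matrix and a state invariant under the amenable quantum group $\hat H$. Its classical models are Furstenberg's theory of random matrix products~\cite{Fur}, the projective factors of Nevo and Zimmer~\cite{NZ} and double ergodicity of Poisson boundaries~\cite{Kai}. The idea of passing from stationary states to simplicity is due to Hartman and Kalantar~\cite{HK}; see also~\cite{ASV} for boundary methods in the quantum setting. For groups this passage relies on freeness of the boundary action. We replace freeness by minimality of the torus action on the linking algebra, which is the second main step of the paper.

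The applications are collected in the last section. Our methods use the structure of $q$-deformations in an essential way, and we do not resolve the nuclearity problem for arbitrary compact quantum groups.

\bigskip

\section{Linking algebras}\label{s1}

Our conventions are those of~\cite{NT,Nes}, and all compact quantum groups are taken in reduced form. Throughout the paper $H$ is either the $q$-deformation, $0<q<1$, of a nontrivial compact connected semisimple Lie group, or $\SU_q(2)$ with $-1<q<0$. Any normalization of the invariant form $(\cdot,\cdot)$ is allowed. We denote by $T\subset H$ the maximal torus and by $\hat T$ the weight lattice. We use the same letter for an object $V$ of $\Rep H$ and for its Hilbert space, and write $d_V$ for the quantum dimension. We put $|x|^2=x^*x$, and often abbreviate $1\otimes x$ and $s\otimes1$ to $x$ and $s$.

Let $F$ and $F'$ be unitary fiber functors on $\Rep H$. We write $F_V$ for $F(V)$ and suppress the tensor structure. By~\cite{BDRV} there is a unital $*$-algebra $\OO(F,F')$ with unitaries $X^V\in B(F'_V,F_V)\otimes\OO(F,F')$ such that
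$$
X^{V\otimes W}=X^V_{13}X^W_{23},\qquad F(s)X^V=X^WF'(s)\ \ \text{for}\ \ s\in\Hom_H(V,W),
$$
and the coefficients of $X^V$, for $V$ running through the irreducible representations, form a basis. The superscript will be omitted when $V$ is clear. The functional $h$ that kills the coefficients of the nontrivial irreducible representations and satisfies $h(1)=1$ is a faithful state. Its GNS-representation generates a C$^*$-algebra $C(F,F')$ and a von Neumann algebra $L^\infty(F,F')$, on which $h$ remains faithful. The formula $(\iota\otimes\Delta)(X)=X_{12}X_{13}$ defines embeddings
$$
\Delta\colon C(F,F'')\to C(F,F')\otimes C(F',F''),\quad\text{with}\quad (h\otimes\iota)\Delta=h(\cdot)1,\quad(\iota\otimes h)\Delta=h(\cdot)1.
$$

Each fiber functor defines a compact quantum group, whose Woronowicz character $\rho$ acts on the spaces $F_V$. Choose orthonormal eigenbases in $F_V$ and $F'_V$, with eigenvalues $\rho_i$ and $\rho'_j$, and write $X^V=(x_{ij})$. Then
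\begin{equation}\label{econj}
\sum_i\rho_ix_{ij}x_{il}^*=\delta_{jl}\rho'_j,\qquad \sum_j(\rho'_j)^{-1}x_{ij}^*x_{kj}=\delta_{ik}\rho_i^{-1}.
\end{equation}
Coefficients of inequivalent irreducible representations are orthogonal, and for irreducible $V$ we have
\begin{equation}\label{eorth}
h(x_{ij}x_{kl}^*)=\delta_{ik}\delta_{jl}\,\rho'_j/d_V,\qquad h(x_{ij}^*x_{kl})=\delta_{ik}\delta_{jl}\,\rho_i^{-1}/d_V.
\end{equation}
Thus $h(xy)=h(y\sigma(x))$, where $\sigma(x_{ij})=\rho_i\rho'_jx_{ij}$.

For any fiber functor and any $V$, consider the states $\varphi=d_V^{-1}\Tr(\cdot\,\rho^{-1})$ and $\psi=d_V^{-1}\Tr(\cdot\,\rho)$ on $B(F_V)$. By \eqref{econj}, for scalar matrices $s$ we have
\begin{equation}\label{etrace}
(\psi\otimes\iota)(XsX^*)=\psi(s)1,\qquad(\varphi\otimes\iota)(X^*sX)=\varphi(s)1,
\end{equation}
and the formula for $\sigma$ gives
\begin{equation}\label{ehaar}
(\varphi\otimes h)(XxX^*)=(\psi\otimes h)(x)\ \ \text{for}\ \ x\in B(F'_V)\otimes L^\infty(F,F').
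\end{equation}

Fix a self-conjugate representation $S$ of $H$ that contains the trivial one and generates $\Rep H$. Put $S^n=S^{\otimes n}$ and
$$
\alpha_n(x)=X^{S^n}(1\otimes x)X^{S^n*},\qquad \hat x_n=(\iota\otimes h)\alpha_n(x)\in B(F_{S^n}).
$$
A state $\omega$ on $C(F,F')$ is called \emph{stationary} if $(\varphi\otimes\omega)\alpha_1=\omega$. The same identity then holds for all $\alpha_n$. The state $h$ is stationary, and so is every state satisfying $\omega(xy)=\omega(y\sigma(x))$. A stationary state $\omega$ is faithful on the von Neumann algebra generated in its GNS-representation. Indeed, if $\omega(x^*x)=0$, then $(\varphi\otimes\omega)\alpha_n(x^*x)=0$, so $x$ kills the vectors defined by the coefficients of $X^{S^n*}$, and these vectors span a dense subspace.

\medskip

From now on $F$ is a fixed unitary fiber functor, $G$ is the compact quantum group it defines, and $E$ is the canonical fiber functor of $H$. We give separate names to four algebras and their unitaries:
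\begin{align*}
&\C[G]=\OO(F,F),\ \ U;&&\B=\OO(F,E),\ \ Y=(y_{ia});\\
&\C[H]=\OO(E,E),\ \ u;&&\tilde\B=\OO(E,F),\ \ Z=(z_{ai}).
\end{align*}
The index $a$ refers to a basis of weight vectors in $V$, and the corresponding eigenvalue of the Woronowicz character of $H$ is denoted by $r_a$. We write $\Delta(U)=YZ$ and $\Delta(u)=ZY$. Since $H$ is coamenable, $B=C(F,E)$ and $\tilde B=C(E,F)$ are the universal C$^*$-completions of $\B$ and $\tilde\B$, see~\cite{BDRV}. We put $N=L^\infty(F,E)$.

The torus acts on $B$ and $N$ by $Y\mapsto Yt$, and on $\tilde B$ by $Z\mapsto t^{-1}Z$. Weights of elements and the notation $\B^T$, $N^T$, $\tilde\B^T$ refer to these actions. The algebras $\B^T$ and $\tilde\B^T$ are spanned by the coefficients of $Y^WsY^{W*}$ and $Z^{W*}sZ^W$, respectively, where $s\in\End_T(W)$.

\medskip

We will use three groups of known facts about $H$.

The first concerns the $R$-matrix, see e.g.~\cite{NT}. Let $Q_\nu$ act on vectors of weight $\mu$ as the scalar $q^{(\nu,\mu)}$, where for $q<0$ we fix a logarithm of $q$. There are invertible operators $\RR$ on $V\otimes W$ whose compositions $\hat\RR$ with the flip lie in $\Hom_H(V\otimes W,W\otimes V)$, and
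\begin{equation}\label{eR}
\RR(v\otimes w)\in q^{(\mu,\nu)}v\otimes w+\bigoplus_{\gamma>0}V(\mu-\gamma)\otimes W(\nu+\gamma)\ \ \text{for}\ \ v\in V(\mu),\ w\in W(\nu).
\end{equation}
Let $V_\lambda$ be the irreducible representation with highest weight $\lambda$. Let $\xi$ and $\eta$ be unit vectors in it of highest weight and of lowest weight $w_0\lambda$, and put $c_\lambda=u_{\eta\xi}$. By \eqref{eR}, on $V\otimes V_\lambda$ we have
\begin{equation}\label{eextr}
\hat\RR(v\otimes\xi)=\xi\otimes Q_\lambda v,\qquad(\eta^*\otimes1)\hat\RR=Q_{w_0\lambda}\otimes\eta^*.
\end{equation}
This gives the first of the identities
\begin{equation}\label{ecomm}
c_\lambda u=Q_{w_0\lambda}uQ_\lambda^{-1}c_\lambda,\qquad c_\lambda^*u=Q^*_{w_0\lambda}u(Q^*_\lambda)^{-1}c_\lambda^*,
\end{equation}
and the second follows from the first by unitarity of $u$. In particular, $c_\lambda$ is normal, and in any representation of $C(H)$ its support projection commutes with $C(H)$. We fix a regular dominant weight $\Lambda\in\hat T$.

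The second group consists of consequences of Soibelman's description of the irreducible representations of $C(H)$, see~\cite{KS}:
\begin{itemize}
\item[(S1)] the elements $c_\lambda$ have support $1$ in $L^\infty(H)$;
\item[(S2)] if $\kappa$ is a state on $C(H)$ and $c_\Lambda$ is injective in its GNS-representation, then $\kappa|_{C(H/T)}$ extends to a normal state on $L^\infty(H/T)$;
\item[(S3)] the closed quantum subgroups of $H$ containing $T$ are the \emph{Levi subgroups}, that is, the $q$-deformations of the subgroups generated by $T$ and a set of simple root subgroups.
\end{itemize}
We recall the reasons, passing to the simply connected cover if necessary. The irreducible representations are $\pi_w\otimes\pi_t$, with $w$ in the Weyl group and $t\in T$, and their restrictions to $C(H/T)$ do not depend on $t$. The operators $\pi_{w_0}(c_\lambda)$ are injective, while $\pi_w(c_\Lambda)=0$ for $w\ne w_0$. Only $w=w_0$ occurs in the GNS-representation of $h$, see~\cite{RY}. This gives (S1) and (S2). If $T\subset L\subset H$, then the set of $w$ such that $\pi_w$ factors through $\C[L]$ is closed under taking subwords and reduced products. It is therefore a standard parabolic subgroup, which gives (S3).

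The following lemma is close to the description of the center of $L^\infty(H)$ in~\cite{Tom3}.

\begin{lemma}\label{lk}
For any $\mu\in\hat T$ and $t\in T$ there exist $t'\in T$ and a unitary $k\in L^\infty(H)$, homogeneous for the left translations by $T$ and of weight $\mu$ for the right translations, such that $ku^V=t'u^Vtk$ for all $V$.
\end{lemma}

\bp The pairs $(\mu,t)$ with this property form a subgroup of $\hat T\times T$. By (S1) and \eqref{ecomm}, the unitaries $|c_\lambda|^{i\tau}$, $\tau\in\mathbb R$, show that it contains the pairs $(0,|Q_\lambda|^{-i\tau})$, which generate $\{0\}\times T$. The unitary in the polar decomposition of $c_\lambda$ shows that it contains a pair with first component $\lambda$, and the dominant weights generate $\hat T$.
\ep

The third fact is the identification of the Poisson boundary of $\hat H$ with $H/T$. It was proved for $\SU_q(2)$ in~\cite{Izu}, for $\SU_q(n)$ in~\cite{INT} and in general in~\cite{Tom2}. We need only multiplicativity of the Poisson integral, which implies that $\varphi(|\hat b_n|^2)\to h(|b|^2)$ for $b\in C(H/T)$. Equivalently, $(\varphi\otimes h)(|\alpha_n(b)-\hat b_n|^2)\to0$. Take $s\in\End_T(W)$ and apply this to the coefficients $b$ of $u^Wsu^{W*}$. Using \eqref{ehaar} we get
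\begin{equation}\label{epois}
\psi(|1\otimes s-s_n|^2)\to0,\quad\text{where}\quad s_n=(\iota\otimes h)\big(u(1\otimes s)u^*\big)\in\End_H(S^n\otimes W).
\end{equation}
This statement no longer involves the algebra $C(H)$, so we can use it for the linking algebras. For $x\in\tilde B$ put $\beta_n(x)=Z^{S^n*}(1\otimes x)Z^{S^n}$.

\begin{lemma}\label{lprox}
{\rm(i)} For every $b\in\B^T$ there is a bounded sequence of positive operators $D_n\in\End_T(S^n)$ such that $\psi(D_n)\to0$ and $|\alpha_n(b)-\hat b_n|^2\le YD_nY^*$. In particular, $(\varphi\otimes h)(|\alpha_n(b)-\hat b_n|^2)\to0$, and this convergence holds for all $b\in N^T$.

{\rm(ii)} For every $b\in\tilde\B^T$ there are $b_n\in B(F_{S^n})$ such that $\|(\varphi\otimes\iota)(|\beta_n(b)-b_n|^2)\|\to0$.
\end{lemma}

\bp (i) We may assume that $b$ is a coefficient of $Y^WsY^{W*}$. By \eqref{eorth}, on $F_{S^n\otimes W}$ we have $(\iota\otimes h)(Y(1\otimes s)Y^*)=F(s_n)=Ys_nY^*$. Hence $\alpha_n(b)-\hat b_n$ is a coefficient, with respect to the leg $F_W$, of $x_n=Y(1\otimes s-s_n)Y^*$. For a constant $C$ depending only on $W$ we therefore get, using \eqref{etrace},
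$$
|\alpha_n(b)-\hat b_n|^2\le C(\iota\otimes\psi\otimes\iota)(|x_n|^2)=YD_nY^*,\quad\text{where}\quad D_n=C(\iota\otimes\psi)(|1\otimes s-s_n|^2).
$$
The remaining claims follow from \eqref{epois} and \eqref{ehaar}, since the maps $\alpha_n$ preserve the $L^2$-norms.

(ii) The canonical anti-isomorphisms $B(V)\to B(\bar V)$ preserve $H$-morphisms and $T$-morphisms, reverse the order of tensor factors and exchange $\varphi$ and $\psi$. So by \eqref{epois}, for every $s\in\End_T(W)$ there are $s'_n\in\End_H(W\otimes S^n)$ with $\varphi(|s\otimes1-s'_n|^2)\to0$. By \eqref{etrace},
$$
(\varphi\otimes\iota)\big(|Z^*(s\otimes1)Z-F(s_n')|^2\big)=\varphi(|s\otimes1-s'_n|^2)1.
$$
It remains to take coefficients with respect to $F_W$.
\ep

We finish the section with a form of double ergodicity. Let $M$ be a von Neumann algebra with a faithful normal state $\omega$. By an \emph{isometric sequence} on $M$ we mean a sequence of maps $\gamma_n\colon M\to B(F_{S^n})\otimes M$ of the form $x\mapsto v_n(1\otimes x)w_n$, where $v_n$ and $w_n$ are matrices over $M$, that are isometric for the $L^2$-norms defined by $\omega$ and $\varphi\otimes\omega$. We say that the sequence \emph{contracts} a von Neumann subalgebra $M_0$ if for every $x\in M_0$ the $L^2$-distance from $\gamma_n(x)$ to $B(F_{S^n})\otimes1$ tends to zero. For example, $(\alpha_n)_n$ contracts $N^T$.

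\begin{lemma}\label{lerg}
Let $(\gamma_n)_n$ and $(\gamma'_n)_n$ be isometric sequences on $M_1$ and $M_2$, and assume that the first one contracts $M_0\subset M_1$. If $x\in M_0\bar\otimes M_2$ satisfies $(\gamma_n\otimes\iota)(x)=(\iota\otimes\gamma'_n)(x)$ in $B(F_{S^n})\otimes M_1\bar\otimes M_2$ for all $n$, then $x\in1\otimes M_2$.
\end{lemma}

\bp Let $e$ be the projection onto $L^2(M_1)\ominus\C1$. Since $\gamma'_n$ is isometric and does not act on the leg $M_1$, we have
$$
\|(e\otimes1)x\|_2=\|(e\otimes\gamma'_n)x\|_2=\|(e\gamma_n\otimes1)x\|_2.
$$
The contractions $e\gamma_n$ converge to zero strongly on $L^2(M_0)$, so the right hand side tends to zero.
\ep

\bigskip

\section{Cuspidal fiber functors}\label{s2}

The structure of $C(G)$ will be governed by the following property.

\begin{definition}
A unitary fiber functor $F$ on $\Rep H$ is called \emph{cuspidal} if it is not isomorphic to the composition of the restriction functor $\Rep H\to\Rep L$ with a unitary fiber functor on $\Rep L$, for any Levi subgroup $L\ne H$.
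\end{definition}

We can now state the main theorem.

\begin{theorem}\label{tmain}
Let $G$ be the compact quantum group defined by a unitary fiber functor $F$ on $\Rep H$. Then the following conditions are equivalent:
\begin{itemize}
\item[(i)] $F$ is cuspidal;
\item[(ii)] the Haar state is the only stationary state on $C(G)$;
\item[(iii)] the C$^*$-algebra $C(G)$ is simple.
\end{itemize}
If they hold, then the Haar state is the only state $\omega$ on $C(G)$ satisfying the KMS condition $\omega(xy)=\omega(y\sigma(x))$, and $L^\infty(G)$ is a noninjective factor. This factor is of type $\mathrm{II}_1$ if $G$ is of Kac type, and of type $\mathrm{III}$ otherwise.
\end{theorem}

The proof will be completed in Section~\ref{s4}. We start with the easy implication.

\begin{lemma}\label{lquot}
Assume $F$ factors through a unitary fiber functor $F_L$ on $\Rep L$ for a Levi subgroup $L\ne H$, and let $G_L$ be the quantum group defined by $F_L$. Then $C(G_L)$ is a proper quotient of $C(G)$.
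\end{lemma}

\bp Let $B_L$ and $\tilde B_L$ be the reduced linking algebras between $G_L$ and $L$. By universality of $B$ and $\tilde B$, restriction of representations defines homomorphisms $B\to B_L$ and $\tilde B\to\tilde B_L$. Their tensor product maps $\Delta(C(G))$ onto $\Delta(C(G_L))$. If $s\in\End_L(V)\setminus\End_H(V)$, then $F_L(s)$ does not commute with $U^V$, but it commutes with the image of $U^V$. So the kernel is nonzero.
\ep

In the opposite direction, Levi subgroups will be produced by the next lemma.

\begin{lemma}\label{lcrit}
Assume there are a unital representation $\pi$ of $\tilde B$ on a nonzero Hilbert space and an operator $s\in\End_T(V)\setminus\End_H(V)$ such that $(\iota\otimes\pi)(Z^*sZ)$ is a scalar matrix. Then $F$ is not cuspidal.
\end{lemma}

\bp Write $Z_\pi=(\iota\otimes\pi)(Z)$. Let $\D(V_1,V_2)$ be the space of $s\in\Hom_T(V_1,V_2)$ such that $sZ_\pi^{V_1}=Z_\pi^{V_2}s'$ for some, necessarily unique, $s'\in B(F_{V_1},F_{V_2})$. These spaces contain the $H$-morphisms, for which $s'=F(s)$. They are closed under composition, adjoints and tensor products, and the map $s\mapsto s'$ respects these operations. By Woronowicz's duality, $\D(V_1,V_2)=\Hom_L(V_1,V_2)$ for a closed quantum subgroup $T\subset L\subset H$, and by assumption $L\neq H$. The map $s\mapsto s'$ extends to a unitary fiber functor on the subobject completion $\Rep L$ of $\D$.
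\ep

We will apply this lemma to representations coming from a particular state. Since $\hat H$ is amenable, there is a state $m$ on $\tilde B$ such that
\begin{equation}\label{einv}
(\iota\otimes m)\big(Z^V(1\otimes x)Z^{V*}\big)=m(x)1\ \ \text{for all}\ \ V\ \ \text{and}\ \ x\in\tilde B.
\end{equation}
To construct it, take any state $\omega$ and apply an invariant mean to the element of $\ell^\infty(\hat H)$ with components $(\iota\otimes\omega)(Z^V(1\otimes x)Z^{V*})$. We fix $m$, denote by $(\pi_m,\HH)$ its GNS-representation and put $\tilde N=\pi_m(\tilde B)''$.

\begin{lemma}\label{lm}
We have $(\varphi\otimes m)(ZxZ^*)=(\varphi\otimes m)(x)$ for all $x\in B(F_V)\otimes\tilde N$. The state $m$ is faithful on $\tilde N$, and $(\beta_n)_n$ is an isometric sequence on $\tilde N$ that contracts $\pi_m(\tilde\B^T)''$.
\end{lemma}

\bp By \eqref{einv}, $\sum_im(z_{ai}xz_{a'j}z_{a'i}^*)=\delta_{aa'}m(xz_{a'j})$ for $x\in\tilde N$. Multiplying by $r_{a'}$, summing over $a'$ and using \eqref{econj}, we get
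$$
\rho_j\,m(z_{aj}x)=r_a\,m(xz_{aj}).
$$
Therefore $\sum_ar_a^{-1}m(z_{aj}xz_{al}^*)=\delta_{jl}\rho_j^{-1}m(x)$, which is the first claim. It implies that $(\varphi\otimes m)\beta_n=m$. Faithfulness now follows in the same way as for stationary states, and the last claim follows from Lemma~\ref{lprox}(ii).
\ep

Recall that $\eta$ denotes a lowest weight vector. The next result says, in effect, that for cuspidal $F$ the state $m$ is not concentrated on a hyperplane.

\begin{proposition}\label{pindep}
If $F$ is cuspidal, then the coefficients $\pi_m(z_{\eta j})$ of the row $\eta^*Z^{V_\Lambda}$ are linearly independent.
\end{proposition}

\bp We work in $\tilde N$ and omit $\pi_m$. Put $f(w)=\eta^*Z^{V_\Lambda}w\in\tilde N$ for $w\in F_{V_\Lambda}$, and let $W$ be the kernel of $f$. Since $Z$ is unitary, $W\ne F_{V_\Lambda}$. We have to show that $W=0$.

For any $V$ we have $\hat\RR Z^V_{13}Z^{V_\Lambda}_{23}=Z^{V_\Lambda}_{13}Z^V_{23}F(\hat\RR)$. Multiply this by $\eta^*\otimes1$ on the left. By \eqref{eextr}, the left hand side then vanishes on $F_V\otimes W$. Hence, if a vector in $F(\hat\RR)(F_V\otimes W)$ has components $w_j\in F_{V_\Lambda}$ with respect to the basis of $F_V$, then $\sum_jf(w_j)z_{aj}=0$ for all $a$. Multiplying by $r_az_{al}^*$ on the right and summing over $a$ gives $f(w_l)=0$. Comparing dimensions, we conclude that
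\begin{equation}\label{eW}
F(\hat\RR)(F_V\otimes W)=W\otimes F_V.
\end{equation}

Let $p_W$ be the projection onto $W$. Consider the projections
$$
p=Zp_WZ^*\in B(V_\Lambda)\otimes\tilde N,\qquad p^V=Z^V_{13}p_{23}Z^{V*}_{13}\in B(V)\otimes B(V_\Lambda)\otimes\tilde N,
$$
and let $\W\subset V_\Lambda\otimes\HH$ be the range of $p$. The range of $p^V$ is $Z^{V\otimes V_\Lambda}(F_V\otimes W\otimes\HH)$. By \eqref{eW}, the operator $\hat\RR$ maps it onto $Z^{V_\Lambda\otimes V}(W\otimes F_V\otimes\HH)$. In other words,
\begin{equation}\label{erange}
\operatorname{ran}p^V=\RR^{-1}(V\otimes\W).
\end{equation}
On the other hand, \eqref{einv} gives
\begin{equation}\label{epinv}
(\iota\otimes\iota\otimes m)(p^V)=1\otimes(\iota\otimes m)(p).
\end{equation}

We claim that $p$ commutes with $T$. Fix an antidominant weight $\nu$, and let $p_n$ be the projection onto $Q_\nu^{-n}\W$. Take a representation $V$ with a unit lowest weight vector $\zeta$ of weight $n\nu$. By \eqref{eR} and \eqref{erange}, the range of $p^V$ contains $\zeta\otimes Q_\nu^{-n}\W$. Then \eqref{epinv} shows that
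\begin{equation}\label{emono}
(\iota\otimes m)(p)\ge(\iota\otimes m)(p_n)\ \ \text{for all}\ \ n.
\end{equation}
Write $Q_\nu^{-1}=\sum_k\theta_ke_k$ on $V_\Lambda$, where the $e_k$ are the spectral projections and $|\theta_1|>|\theta_2|>\cdots$. Assume by induction that $p$ commutes with $e_j$ for $j<k$. Then every vector of $e_k\W$ has the form $e_kw$, where $w\in\W$ and $e_jw=0$ for $j<k$. For such $w$ we have $\theta_k^{-n}Q_\nu^{-n}w\to e_kw$. It follows that every weak cluster point of $(p_n)_n$ dominates the projection onto the closure of $e_k\W$, which is the support $p'$ of $e_kpe_k$. By \eqref{emono} we get $(\Tr\otimes m)(e_kpe_k)\ge(\Tr\otimes m)(p')$. As $e_kpe_k\le p'$ and $m$ is faithful, $e_kpe_k$ is a projection, so $p$ commutes with $e_k$. Thus $p$ commutes with $Q_\nu$ for all antidominant $\nu$, which proves the claim.

By the claim, both $\operatorname{ran}p^V$ and $V\otimes\W$ are graded by the weights of $V_\Lambda$. Let $v\in\operatorname{ran}p^V$ be homogeneous of weight $\mu$ for this grading. By \eqref{eR}, the component of weight $\mu$ of $\RR v\in V\otimes\W$ equals $(Q_\mu\otimes1)v$, and hence $v\in V\otimes\W$. So $p^V\le1\otimes p$. By \eqref{epinv} and faithfulness of $m$ we get $p^V=1\otimes p$ for all $V$. This means that the coefficients of $p$ are central in $\pi_m(\tilde B)$.

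In any irreducible representation of $\pi_m(\tilde B)$ the projection $p$ therefore becomes a scalar matrix $s\in\End_T(V_\Lambda)$ with $Z^*sZ=p_W$. By Lemma~\ref{lcrit} we must have $s\in\End_H(V_\Lambda)=\C1$. Hence $W=0$.
\ep

\bigskip

\section{The quantum flag manifold}\label{s3}

In this section and the next we assume that $F$ is cuspidal, except in the proof of Theorem~\ref{tmain}. We need two properties of the inclusion $\B^T\subset\B$. The first is uniqueness of the stationary state.

\begin{proposition}\label{pstat}
Every stationary state $\omega$ on $B$ coincides with $h$ on $\B^T$.
\end{proposition}

\bp Put $N_\omega=\pi_\omega(B)''$. Consider the representation $(\pi_m\otimes\pi_\omega)\Delta$ of $C(H)$, and let $e\in\tilde N\bar\otimes N_\omega$ be the support of the image of $c_\Lambda^*c_\Lambda$. It belongs to $\pi_m(\tilde\B^T)''\bar\otimes N_\omega$ and commutes with $ZY$. The latter property can be written as $Z^*eZ=YeY^*$, so $(\beta_n\otimes\iota)(e)=(\iota\otimes\alpha_n)(e)$. By Lemmas~\ref{lm} and~\ref{lerg} we have $e=1\otimes e_0$ for a projection $e_0\in N_\omega$.

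Now $\Delta(c_\Lambda)=\sum_jz_{\eta j}\otimes y_{j\xi}$. Proposition~\ref{pindep} implies that $\pi_\omega(y_{j\xi})(1-e_0)=0$ for all $j$. Since $\sum_jy_{j\xi}^*y_{j\xi}=1$, we get $e_0=1$. Therefore, by (S2), the restriction of $\kappa=(m\otimes\omega)\Delta$ to $C(H/T)$ is normal.

Take $b\in\B^T$, let $D_n$ be as in Lemma~\ref{lprox}(i), and put $x_n=(\varphi\otimes\iota)(uD_nu^*)$. This is a bounded sequence of positive elements of $C(H/T)$ with $h(x_n)=\psi(D_n)\to0$. Hence $\kappa(x_n)\to0$. By Lemma~\ref{lm},
$$
\kappa(x_n)=(\varphi\otimes m\otimes\omega)(ZYD_nY^*Z^*)=(\varphi\otimes\omega)(YD_nY^*).
$$
Since $\omega(b)-h(b)=(\varphi\otimes\omega)(\alpha_n(b)-\hat b_n)$, we obtain $|\omega(b)-h(b)|^2\le\kappa(x_n)\to0$.
\ep

The second property is that $N^T$ has trivial relative commutant in $N$. To determine the type of $L^\infty(G)$ we will need a twisted version of it. Let $T_F$ be the closure of $\{\rho^{i\tau}\mid\tau\in\mathbb R\}$ in the compact group of unitary monoidal automorphisms of $F$. Every $g\in T_F$ defines an $h$-preserving automorphism $\ell_g$ of $N$ by $Y\mapsto gY$.

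\begin{lemma}\label{leigen}
Assume $x\in N$ is homogeneous with respect to $T$, and there are $g\in T_F$ and $t\in T$ such that $xY^V=gY^Vtx$ for all $V$. Then $x$ is a scalar.
\end{lemma}

\bp The assumption says that $Y(t\otimes x)Y^*=g^*\otimes x$. Hence the elements $x^*x$ and $xx^*$ of $N^T$ are fixed by all $\alpha_n$, and they are scalars by Lemma~\ref{lprox}(i). We may thus assume that $x$ is unitary. Let $\mu$ be its weight, and choose $k$ and $t'$ as in Lemma~\ref{lk}.

Since $(m\otimes h)\Delta=h$ and $m\otimes h$ is faithful, $\Delta$ extends to a normal embedding of $L^\infty(H)$ into $\tilde N\bar\otimes N$. We regard it as an inclusion. Then $kZY=t'ZYtk$, that is, $Y(t\otimes k)Y^*=Z^*(t'^*\otimes k)Z$. The unitary $y=(1\otimes x^*)k$ lies in $\tilde N\bar\otimes N^T$ and satisfies
$$
Y(1\otimes y)Y^*=\big(Y(t\otimes x)Y^*\big)^*\,Y(t\otimes k)Y^*=gZ^*(t'^*\otimes y)Z.
$$
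For $V=S^n$ the maps $gZ^*(t'^*\otimes\cdot)Z$ form an isometric sequence on $\tilde N$, by Lemma~\ref{lm}. As $(\alpha_n)_n$ contracts $N^T$, Lemma~\ref{lerg} shows that $y\in\tilde N\otimes1$. So we can write $k=y\otimes x$, with $y$ a unitary in $\tilde N$.

Let $V$ be a nontrivial irreducible representation. Consider the Fourier coefficients
$$
f=(\iota\otimes h)(ku^{V*})\in B(V),\qquad f'=(\iota\otimes h)(xY^{V*})\in B(F_V,V).
$$
Applying $h$ to the leg $N$ of $ku^*=(y\otimes x)Y^*Z^*$ we get $f\otimes1=(f'\otimes y)Z^*$. Therefore $Z^*f^*fZ=f'^*f'$ is a scalar matrix. Since $k$ is homogeneous for the left translations, $f$ vanishes on all weight spaces except possibly one. Hence $f^*f\in\End_T(V)$, and by Lemma~\ref{lcrit} this operator is a scalar. By semisimplicity $V$ has more than one weight, so $f=0$. It follows that $k$ is a scalar, and then so is $x$.
\ep

\begin{proposition}\label{pmin}
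If $g\in T_F$ and $x\in N$ are such that $xb=\ell_g(b)x$ for all $b\in\B^T$, then $x$ is a scalar. In particular, $(N^T)'\cap N=\C1$.
\end{proposition}

\bp Denote by $N_\nu$ the space of elements of weight $\nu\in\hat T$. By \eqref{econj}, it contains finitely many elements $y_i$ with $\sum_iy_iy_i^*=1$.

We first show that the center $\mathcal Z$ of $N^T$ is trivial. For $z\in\mathcal Z$ put $\theta_\nu(z)=\sum_iy_izy_i^*$. This is the unique element satisfying $\theta_\nu(z)y=yz$ for all $y\in N_\nu$, and from this one sees that $\theta$ is an action of $\hat T$ on $\mathcal Z$. If $e_\nu$ denotes the projection onto $V(\nu)$, then
\begin{equation}\label{etheta}
Y(e_\nu\otimes z)Y^*=Ye_\nu Y^*\theta_\nu(z),\qquad Y^*(1\otimes z)Y=\sum_\nu e_\nu\otimes\theta_{-\nu}(z).
\end{equation}
The second identity, for $V=S$, and \eqref{ehaar} give $h(z)=\sum_\nu\psi(e_\nu)h(\theta_{-\nu}(z))$. Thus $\nu\mapsto h(\theta_\nu(z))$ is a bounded harmonic function on the abelian group $\hat T$. By the Choquet--Deny theorem it is constant.

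By the Weyl formula for $d_V$, there is $c>0$ such that every irreducible $V$ has a weight $\nu$ with $\psi(e_\nu)\ge c$, namely the extremal weight at which the Woronowicz character is largest. Let $z\in\mathcal Z$ be a nonzero projection and $\eps>0$. Apply Lemma~\ref{lprox}(i) and decompose $S^n$ into irreducibles. We find an irreducible $V$ such that $Y(1\otimes z)Y^*$ is within $\eps$ of the scalar matrix $(\iota\otimes h)(Y(1\otimes z)Y^*)$ in the $L^2$-norm. With $\nu$ as above, \eqref{ehaar} and \eqref{etheta} give
$$
c\,h(z)\le(\varphi\otimes h)\big(Y(e_\nu\otimes z)Y^*\big)\le(\varphi\otimes h)\big(\theta_\nu(z)Y(1\otimes z)Y^*\big)\le h(z)^2+\eps.
$$
Hence $h(z)\ge c$, so $\mathcal Z$ is finite dimensional. It is therefore spanned by joint eigenvectors of the automorphisms $\theta_\nu$. Such an eigenvector $z$ satisfies $zY=Ytz$ for some $t\in T$, and it is a scalar by Lemma~\ref{leigen}. Thus $N^T$ is a factor.

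Now let $x$ be as in the statement. Its homogeneous components have the same property, so we may assume that $x$ is homogeneous and nonzero. Then $x^*x$ and $xx^*$ lie in $\mathcal Z$, so we may also assume that $x$ is unitary. The automorphism $\gamma=x^*\ell_g(\cdot)x$ preserves weights and is trivial on $N^T$. On $N_\nu$ it is given by left multiplication by $\sum_i\gamma(y_i)y_i^*$, and this element lies in $\mathcal Z=\C1$. Therefore $\gamma(Y)=Yt^{-1}$ for some $t\in T$. This means that $xY=gYtx$, and Lemma~\ref{leigen} applies.
\ep

\bigskip

\section{Free actions}\label{s4}

The two propositions of the previous section combine into the following independence property.

\begin{lemma}\label{lprod}
Let $C$ be a unital C$^*$-algebra and $X\in B(\C^k,S)\otimes C$ be a coisometry. Assume $\theta$ is a state on $B\otimes C$ that is invariant under the map
$$
x\mapsto(\varphi\otimes\iota)\big(Y^S_{12}X_{13}(1\otimes x)X_{13}^*Y^{S*}_{12}\big),
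$$
and whose restriction to $B$ is $T$-invariant. Then $\theta=h\otimes\omega$ for a state $\omega$ on $C$.
\end{lemma}

\bp Put $X^{(n)}=X_{1,n+1}\cdots X_{n,n+1}$ and $\tilde\alpha_n(x)=Y^{S^n}X^{(n)}(1\otimes x)X^{(n)*}Y^{S^n*}$. These maps are unital and completely positive, $(\varphi\otimes\theta)\tilde\alpha_n=\theta$, and
$$
\tilde\alpha_n(y_1xy_2)=\alpha_n(y_1)\tilde\alpha_n(x)\alpha_n(y_2)\ \ \text{for}\ \ y_1,y_2\in B.
$$
In particular, $\theta|_B$ is stationary. By Proposition~\ref{pstat} and $T$-invariance it equals $h$.

Fix $c\in C$ with $0\le c\le1$, and put $f(y)=\theta(y\otimes c)$. Then $0\le f\le h$, and we have to show that $f$ is a multiple of $h$. Take $b\in\B^T$ and $y\in B$, and put $s_n=(\iota\otimes\theta)\tilde\alpha_n(y\otimes c)$. By the Cauchy--Schwarz inequality and Lemma~\ref{lprox}(i), applied to $b^*$ and $\sigma(b)$,
$$
f(by)=\lim_n\varphi(\hat b_ns_n),\qquad f(y\sigma(b))=\lim_n\varphi\big(s_n\widehat{\sigma(b)}_n\big).
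$$
Since $h\sigma=h$, we have $\widehat{\sigma(b)}_n=\rho^{-1}\hat b_n\rho$. The two sequences are therefore equal, and
\begin{equation}\label{ef}
f(by)=f(y\sigma(b)).
\end{equation}

Let $\Omega\in L^2(N)$ be the cyclic vector of $h$ and $J$ be the modular conjugation. We have $f(y)=(x'y\Omega,\Omega)$ for some $x'\in N'$. Let $b'\in N'$ be the operator $y\Omega\mapsto y\sigma(b)\Omega$. Then $b'^*\Omega=b^*\Omega$, so \eqref{ef} reads $(b'x'y\Omega,\Omega)=(x'b'y\Omega,\Omega)$. As $\Omega$ is cyclic for $N$ and separating for $N'$, the operators $x'$ and $b'$ commute. The operators $b'$ generate $JN^TJ$. Hence $Jx'J\in(N^T)'\cap N$, and $x'$ is a scalar by Proposition~\ref{pmin}.
\ep

Consider a continuous action $\delta\colon D\to C(G)\otimes D$ on a unital C$^*$-algebra. As in~\cite{Nes}, $\delta$ is assumed to be injective, so the conditional expectation $\EE=(h\otimes\iota)\delta$ onto $D^G$ is faithful. The spectral functor of the action is given by the $D^G$-correspondences
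$$
(F_V\otimes D)^G=\{X\in F_V\otimes D\mid(\iota\otimes\delta)(X)=U_{12}X_{13}\}.
$$
The action is called \emph{free} if $(F_V\otimes D)^GD$ spans a dense subspace of $F_V\otimes D$ for every $V$; see~\cite{DCY0} for equivalent conditions. Under the duality of~\cite{Nes}, free actions correspond to those weak unitary tensor functors that are genuine unitary tensor functors.

For a free action we can find $X_1,\dots,X_k\in(F_S\otimes D)^G$ such that $\sum_iX_iX_i^*$ is invertible. Multiplying by the inverse square root of this element, we get a coisometry $X\in B(\C^k,F_S)\otimes D$ such that $(\iota\otimes\delta)(X)=U_{12}X_{13}$. Define a unital completely positive map on $D$ by
$$
P(x)=(\varphi\otimes\iota)\big(X(1\otimes x)X^*\big).
$$

\begin{theorem}\label{tfree}
Assume $G$ is defined by a cuspidal fiber functor and acts freely on a unital C$^*$-algebra $D$. Then every $P$-invariant state on $D$ is $G$-invariant, and every maximal ideal of $D$ is $G$-invariant. In particular, if $D^G$ is simple, then $D$ is simple.
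\end{theorem}

\bp Embed $D$ into $B\otimes\tilde B\otimes D$ by $(\Delta\otimes\iota)\delta$. The image of $X$ is $YZX$. Hence $P$ is the restriction of the map $\tilde P$ from Lemma~\ref{lprod} defined by $C=\tilde B\otimes D$ and the coisometry $ZX$. The diagonal action of $T$ on $B\otimes\tilde B$ fixes $YZ$, so it is trivial on $D$ and commutes with $\tilde P$. By the Markov--Kakutani theorem, a $P$-invariant state $\theta$ on $D$ extends to a state invariant under both $\tilde P$ and $T$. By Lemma~\ref{lprod} the extension has the form $h\otimes\omega$. Since $(h\otimes\iota)\Delta=h(\cdot)1$, we get $\theta(x)=\omega(1\otimes\EE(x))$. Thus $(\iota\otimes\theta)\delta=\theta(\cdot)1$.

Let $I$ be a maximal ideal. As $P(I)\subset I$, there is a $P$-invariant state $\theta$ vanishing on $I$, and then $I=\ker\pi_\theta$. For $x\in I$, $y\in D$ and $c\in C(G)$ we have
$$
(h\otimes\theta)\big(|\delta(x)\delta(y)(c\otimes1)|^2\big)=h(|c|^2)\theta(|xy|^2)=0.
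$$
The elements $\delta(y)(c\otimes1)$ span a dense subspace of $C(G)\otimes D$, so $(\iota\otimes\pi_\theta)\delta(x)=0$. Therefore $(f\otimes\iota)\delta(I)\subset I$ for all $f\in C(G)^*$, that is, $I$ is invariant. In particular, $\EE(I)\subset I\cap D^G$. If $D^G$ is simple, this forces $\EE(I)=0$, hence $I=0$.
\ep

Two more lemmas are needed for the statements about $L^\infty(G)$.

\begin{lemma}\label{lnoninj}
There is no unital completely positive map $\Psi\colon B\otimes\tilde B\to L^\infty(G)$ such that $\Psi(\Delta(x))=x$ for all $x\in C(G)$.
\end{lemma}

\bp Such a map is a $C(G)$-bimodule map, so the state $\theta=h\Psi$ satisfies
\begin{equation}\label{ekms}
\theta(\Delta(U_{ij})x)=\rho_i\rho_j\,\theta(x\Delta(U_{ij}))\ \ \text{for}\ \ x\in B\otimes\tilde B.
\end{equation}
Replacing $\theta$ by its average over the diagonal action of $T$ preserves this property. By \eqref{ekms}, Lemma~\ref{lprod} applies with $C=\tilde B$ and $X=Z^S$. So $\theta=h\otimes\omega$, where $\omega$ is $T$-invariant. Take $V$ irreducible and $x=y_{ia}^*\otimes z$ in \eqref{ekms}. Using \eqref{eorth} we get
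\begin{equation}\label{eomega}
r_a\,\omega(z_{aj}z)=\rho_j\,\omega(zz_{aj})\ \ \text{for}\ \ z\in\tilde B.
\end{equation}

Let $R\colon B\to\tilde B$ be the unitary antipode, that is, the $*$-anti-isomorphism given by $R(y_{ja})=\rho_j^{-1/2}r_a^{1/2}z_{aj}^*$. By \eqref{eomega}, for $y\in B$ we have
$$
\sum_{j,a}\rho_j^{-1}\omega R(y_{ja}yy_{ja}^*)=\sum_{j,a}\rho_j^{-2}r_a\,\omega(z_{aj}R(y)z_{aj}^*)=\sum_{j,a}\rho_j^{-1}\omega(R(y)z_{aj}^*z_{aj})=d_V\,\omega R(y).
$$
Thus $\omega R$ is stationary and $T$-invariant. By Proposition~\ref{pstat} it equals $h$, and hence $\omega=h$. But $h(z_{aj}z)=r_a\rho_jh(zz_{aj})$. Comparing this with \eqref{eomega} we get $r_a=1$ for all $V$ and $a$. This is impossible, since $H$ is not of Kac type.
\ep

\begin{lemma}\label{louter}
If $g\in T_F$ and a unitary $v\in L^\infty(G)$ satisfies $vU^Vv^*=gU^Vg$ for all $V$, then $v$ is a scalar.
\end{lemma}

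\bp Using $\Delta$ and the faithful state $h\otimes m$, regard $L^\infty(G)$ as a subalgebra of $N\bar\otimes\tilde N$. For $V=S^n$ put $\tilde\alpha_n(x)=YZ(1\otimes x)Z^*Y^*$. By \eqref{einv} and stationarity of $h$, this is an isometric sequence on $N\bar\otimes\tilde N$, and it extends $(\alpha_n)_n$. We have $\tilde\alpha_n(v)=w_ng^*v$, where the unitary $w_n=YZg^*Z^*Y^*$ commutes with $\alpha_n(N)$.

Take $b\in\B^T$ and put $b'=\ell_g(b)$. Then $\hat b'_n=g^*\hat b_ng$, and therefore
$$
w_n^*\tilde\alpha_n(vb-b'v)=g^*v\big(\alpha_n(b)-\hat b_n\big)-\big(\alpha_n(b')-\hat b'_n\big)g^*v.
$$
The first term on the right tends to zero in the $L^2$-norm by Lemma~\ref{lprox}(i). Since $g$ commutes with $\rho$, the square of the norm of the second term is $(h\otimes m)(v^*x_nv)$, where $x_n=(\varphi\otimes\iota)(|\alpha_n(b')-\hat b'_n|^2)$. The sequence $(x_n)_n$ is bounded and $h(x_n)\to0$, so this term tends to zero as well. Hence $vb=b'v$.

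By Proposition~\ref{pmin}, all slices $(\iota\otimes f)(v)$, $f\in\tilde N_*$, are scalars. So $v\in1\otimes\tilde N$, and then $v=1\otimes(h\otimes\iota)(v)=h(v)1$.
\ep

\bp[Proof of Theorem~\ref{tmain}]
Assume (i). Theorem~\ref{tfree}, applied to $D=C(G)$, $\delta=\Delta$ and $X=U^S$, gives (ii). Every proper ideal of $C(G)$ is annihilated by some stationary state, and $h$ is faithful, so (ii) implies (iii). Finally, (iii) implies (i) by Lemma~\ref{lquot}.

Assume these conditions hold. A state satisfying the KMS condition is stationary, so it equals $h$. Applying this to $h(z\,\cdot)/h(z)$ for a nonzero central projection $z$, we see that $L^\infty(G)$ is a factor. If it were injective, the map $\Delta(x)\mapsto x$ would extend to $B\otimes\tilde B$, contradicting Lemma~\ref{lnoninj}. If $G$ is of Kac type, then $h$ is a trace and the factor is of type $\mathrm{II}_1$. Otherwise the modular group $U\mapsto\rho^{i\tau}U\rho^{i\tau}$ is nontrivial, and by Lemma~\ref{louter} it is not inner. So the factor is of type $\mathrm{III}$.
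\ep

\bigskip

\section{Examples and applications}

Our first application holds for all fiber functors, cuspidal or not. We say that $F$ is \emph{dimension-preserving} if $\dim F_V=\dim V$ for all $V$. Coamenability depends only on the fusion rules and the dimensions, and it determines the latter in terms of the former, see~\cite[Section~2.7]{NT}. Since $H$ is coamenable, $F$ is therefore dimension-preserving exactly when $G$ is coamenable.

\begin{theorem}\label{tnuc}
Let $G$ be a compact quantum group monoidally equivalent to the $q$-deformation of a compact connected semisimple Lie group. Then $C(G)$ is nuclear if and only if $G$ is coamenable.
\end{theorem}

\bp Coamenability implies nuclearity by~\cite{BMT}. Assuming that $C(G)$ is nuclear, we show by induction on the rank of $H$ that $F$ is dimension-preserving.

The algebra $L^\infty(G)$ is injective, so by Theorem~\ref{tmain} the functor $F$ factors through a fiber functor $F_L$ on $\Rep L$ for a Levi subgroup $L\neq H$. It suffices to show that $F_L$ is dimension-preserving. If $L=T$, this is clear, as all irreducible objects of $\Rep T$ are invertible.

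Otherwise consider the subcategory of $\Rep L$ formed by the representations with weights in the root lattice of $L$. It is the representation category of the $q$-deformation of a semisimple group of smaller rank. The restriction of $F_L$ to it defines a C$^*$-subalgebra of $C(G_L)$ that is the image of a conditional expectation. This subalgebra is nuclear by Lemma~\ref{lquot}. By the inductive assumption, $F_L$ preserves dimensions on our subcategory. The subcategory contains $V\otimes\bar V$ for every irreducible representation $V$ of $L$, so $(\dim F_L(V))^2=(\dim V)^2$.
\ep

For $\SU(n)$ the assumption on the category can be replaced by one on the fusion rules.

\begin{corollary}
A compact quantum group with the fusion rules of $\SU(n)$ is coamenable if and only if its reduced C$^*$-algebra is nuclear.
\end{corollary}

\bp By~\cite{KW,Jor}, the representation category is a twist of $\Rep\SU_q(n)$, $0<q\le1$, by a $3$-cocycle on $\mathbb Z/n\mathbb Z$. If $q=1$, the category is amenable, so the quantum group is coamenable. If $q<1$, the degree zero part of the category is $\Rep\mathrm{PSU}_q(n)$. In the nuclear case we apply Theorem~\ref{tnuc} to this part and conclude as in the last paragraph of its proof.
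\ep

In rank one the only proper Levi subgroup is $T$, so every fiber functor that is not dimension-preserving is cuspidal. This allows us to remove all restrictions from the results of Vaes and Vergnioux.

\begin{corollary}
Let $n\ge3$ and $A\in\mathrm{GL}_n(\C)$ be such that $A\bar A=\pm1$. Then $C(O_A^+)$ is simple, the Haar state is its unique KMS state, and $L^\infty(O_A^+)$ is a noninjective full factor. Connes' invariant $\mathrm{Sd}$ of this factor is the group $\Gamma\subset\mathbb R^*_+$ generated by the products $\rho_i\rho_j$ of pairs of eigenvalues of $A^*A$. The factor is of type $\mathrm{II}_1$ if $\Gamma$ is trivial, of type $\mathrm{III}_\lambda$ if $\Gamma=\lambda^{\mathbb Z}$ with $0<\lambda<1$, and of type $\mathrm{III}_1$ otherwise.
\end{corollary}

\bp By~\cite{BDRV}, $G=O_A^+$ is defined by a fiber functor on $\Rep\SU_q(2)$, where $q+q^{-1}=\mp\Tr(A^*A)$ and $0<|q|<1$. This functor sends the two-dimensional representation to $\C^n$. It is therefore cuspidal, and Theorem~\ref{tmain} applies.

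Let $J$ be the modular conjugation on $L^2(G)$. By factoriality, the C$^*$-algebra generated by $C(G)$ and $JC(G)J$ is irreducible. Assume it contains no nonzero compact operators. The Akemann--Ostrand property~\cite{Ver,VV} says that the product map on the algebraic tensor product of $C(G)$ and $JC(G)J$ is continuous for the minimal norm modulo the compact operators. Under our assumption the product map itself is then continuous. Extend it to a completely positive map on $B\otimes\tilde B\otimes JC(G)J$. The restriction of the extension to $B\otimes\tilde B$ takes values in $(JC(G)J)'=L^\infty(G)$, which contradicts Lemma~\ref{lnoninj}. Hence our C$^*$-algebra contains all compact operators, and the factor is full, see~\cite{Mar}.

The closure of the modular group is a compact group of automorphisms of the form $U\mapsto gUg$, $g\in T_F$. By Lemma~\ref{louter} its action is outer. An outer action of a compact group on a separable full factor is minimal~\cite[Theorem~B]{BMO}, so the centralizer of $h$ is a factor. By~\cite{Con}, the invariants $\mathrm{Sd}$ and $\mathrm S$ are then the point spectrum and the spectrum of the modular operator, and the point spectrum is $\Gamma$.
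\ep

The other rank one category gives the quantum automorphism groups.

\begin{corollary}
Let $G$ be the quantum automorphism group of a finite dimensional C$^*$-algebra of dimension at least $5$ equipped with a $\delta$-form. Then $C(G)$ is simple, the Haar state is its unique KMS state, and $L^\infty(G)$ is a noninjective factor. In particular, for all $n\ge5$ the C$^*$-algebra $C(S_n^+)$ is simple with a unique trace, and $L^\infty(S_n^+)$ is a $\mathrm{II}_1$ factor.
\end{corollary}

\bp Let $n$ be the dimension of the algebra. By~\cite{DRV}, $G$ is defined by a fiber functor on $\Rep\mathrm{SO}_q(3)$, where $q+q^{-1}=\delta\ge\sqrt n$. This functor sends the three-dimensional representation to a space of dimension $n-1>3$, so it is cuspidal.
\ep

\begin{example}
Let $F$ be cuspidal and $F'$ be any unitary fiber functor on $\Rep H$. The action of $G$ on $C(F,F')$ is free and ergodic. By Theorem~\ref{tfree}, the algebra $C(F,F')$ is simple and $h$ is its only stationary state. As in the proof of Theorem~\ref{tmain}, it follows that $L^\infty(F,F')$ is a factor. Taking $F'=E$, we see that the ergodic actions of $\SU_q(2)$ with large multiplicities constructed in~\cite{BDRV} are all actions on simple C$^*$-algebras and on factors.
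\end{example}

\begin{example}
Let $G=O_A^+$ with $n\ge3$, and let $D_0$ be a simple unital C$^*$-algebra. By Theorem~\ref{tfree}, the C$^*$-algebra associated in~\cite{Nes} with any unitary tensor functor from $\Rep G$ into the correspondences over $D_0$ is simple. No outerness assumption on the functor is needed. For the monoidally equivalent quantum group $\SU_q(2)$ this fails already for $D_0=\C$, since $C(\SU_q(2))$ has characters.
\end{example}

\bigskip

\end{document}
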